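\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\e}{\epsilon}

\title{\bf The local index theorem on singular\\ complex projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
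\maketitle

\begin{abstract}
Consider an irreducible projective variety $V\subset\CP^n$ of dimension $v$, with the Fubini--Study metric on its regular part, and a Hermitian holomorphic vector bundle on $V$. We prove that the cancellations of the local index theorem survive arbitrary singularities. The heat trace of the Hodge--Kodaira Laplacian on $(0,q)$-forms grows at least like $t^{-v}$ for each $q$, but the $L^1$ norm of the pointwise supertrace is bounded by a power of $\log(1/t)$. For isolated singularities, of any type and in any dimension, we deduce the local Riemann--Roch theorem: the supertrace converges to the usual characteristic form plus explicit point masses. In that case we also show that the Ray--Singer torsion of one bundle relative to another of the same rank exists, and that it is a limit of torsions on a resolution. The proof uses Lipschitz stratifications in place of a normal form for the metric.
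\end{abstract}

\tableofcontents

\section*{Introduction}

The regular part of a singular projective variety, with the metric $g$ induced from $\CP^n$, is an incomplete K\"ahler manifold. Li and Tian \cite{LT} showed that its scalar heat operator is trace class whatever the singularities are. Bei \cite{B1} carried this over to Schr\"odinger operators on vector bundles with potential bounded from below. This covers Dirac operators only under a lower bound on the Weitzenb\"ock term, while the curvature of $g$ is in general unbounded.

A principal reason for studying such heat operators is index theory. On a compact K\"ahler manifold of dimension $v$ the heat kernels on $(0,q)$-forms have size $t^{-v}$ on the diagonal. Patodi \cite{Pat} proved that all the divergent terms cancel in their alternating sum, which tends to the Riemann--Roch form. Heat equation index formulas are known on spaces with cones, horns and iterated edges \cite{Ch,BC,LP,AG}, and on algebraic curves \cite{BPS,BL}. They all rest on a normal form for the metric. Already on a surface, however, $g$ need not be conical: an isolated singular point can emit necks that shrink at several different rates. For general varieties the available results are global. Pardon and Stern \cite{PS} computed the $L^2$-$\db$-cohomology, see also \cite{Ru}. For isolated singularities the spectrum is discrete \cite{OR,B2} and the $K$-homology class has been identified \cite{BP,Lo,B4}. To our knowledge there is no earlier local index theorem for general isolated singularities in any dimension $v\geq2$.

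We now fix the setting. Let $V\subset\CP^n$ be irreducible of dimension $v\geq1$, with $\sing(V)\neq\emptyset$, and let $\delta$ be the distance to $\sing(V)$ in $\CP^n$. Let $E\to V$ be a holomorphic vector bundle with a smooth Hermitian metric $h$. Smooth objects on $V$ are those which locally extend smoothly to $\CP^n$. On $L^2\Omega^{0,\bullet}(\reg(V),E)$ consider
$$\Delta=\bigoplus_q\Delta_q:=(\db_{\min}+\db^t_{\max})^2 .$$
This is the extension whose index, for trivial $E$ of rank one, is the arithmetic genus of a resolution \cite{PS}. Let $k_q(t,x,y)$ be the kernel of $e^{-t\Delta_q}$, and put $\str k(t,x,x):=\sum_q(-1)^q\tr k_q(t,x,x)$. We write $\Str$ for the supertrace of an operator, and $\Td(g)$, $\ch(E,h)$ for the Chern--Weil forms.

The paper is organized as follows. The first section collects background material and introduces K\"ahler metrics $g_\e$ on a resolution $\pi:M\to V$ which degenerate to $g$ as $\e\to0$. The second section constructs almost parallel frames for these metrics. The third section proves spectral estimates that are uniform in $\e$. In the fourth section we let $\e\to0$. The first result obtained there requires no assumption on $\sing(V)$.

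\begin{teo}\label{A}
The operator $e^{-t\Delta}$ is trace class, and there are constants $C,K$ such that
\begin{equation}\label{A1}
\int_{\reg(V)}|\str k(t,x,x)|\dvol_g\leq C\log^K(2/t),\qquad 0<t\leq1 .
\end{equation}
Moreover, for every $\alpha>0$ there are $C,\beta>0$ such that, for $0<t\leq 1$,
\begin{equation}\label{A2}
\int_{\reg(V)}\delta^\alpha\,\Big|\str k(t,x,x)\dvol_g-[\Td(g)\wedge\ch(E,h)]_{2v}\Big|\leq Ct^\beta .
\end{equation}
\end{teo}

Let $Z$ be a connected component of $\sing(V)$, and let $U$ be a neighborhood of $Z$ which meets no other component. Choose a Hermitian metric $\tilde g$ on $\pi^{-1}(U)$ equal to $\pi^*g$ outside a compact set, and put
$$c_Z(E):=\int_{\pi^{-1}(U)}(\Td(\tilde g)-\Td(g))\wedge\ch(E,h).$$
The second result is the local Riemann--Roch theorem.

\begin{teo}\label{B}
Let $\phi$ be a H\"older continuous function on $V$ which is constant on each connected component $Z$ of $\sing(V)$. Then, for some $\beta>0$, as $t\to0$,
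$$\Str(\phi e^{-t\Delta})=\int_{\reg(V)}\phi\,\Td(g)\wedge\ch(E,h)+\sum_Z\phi(Z)\,c_Z(E)+O(t^\beta).$$
In particular, if $V$ has isolated singularities, then against all H\"older continuous functions
$$\str k(t,x,x)\dvol_g\longrightarrow[\Td(g)\wedge\ch(E,h)]_{2v}+\rk(E)\sum_{p\in\sing(V)}\tau_p\,[p],$$
where $[p]$ is the Dirac mass at $p$ and $\tau_p:=c_p(\mathcal O_V)$.
\end{teo}

The last result concerns analytic torsion \cite{RS}. For $\operatorname{Re}s>v$ let $\zeta^E(s):=\sum_q(-1)^qq\sum\lambda^{-s}$, where $\lambda$ runs over the positive eigenvalues of $\Delta_q$. Define $\zeta^E_\e$ in the same way on $(M,g_\e)$. As in \cite{Mu}, we consider differences of zeta functions.

\begin{teo}\label{C}
Assume that $V$ has isolated singularities, and let $E_0,E_1$ be Hermitian holomorphic vector bundles on $V$ of the same rank. Then $\zeta^{E_1}-\zeta^{E_0}$ extends meromorphically to a half-plane $\operatorname{Re}s>-\beta$ with $\beta>0$. It is regular at $0$, and
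$$(\zeta^{E_1}-\zeta^{E_0})'(0)=\lim_{\e\to0}\,(\zeta^{E_1}_\e-\zeta^{E_0}_\e)'(0).$$
\end{teo}

The proofs use no expansion of the heat kernel near $\sing(V)$. A Lipschitz stratification in the sense of Mostowski \cite{Mo,Par,HY} attaches to every point lengths $R_1\geq\dots\geq R_{2v}$, such that $j$ tangent directions are almost parallel on the scale $R_j$. We show that the $j$-th direction contributes to the supertrace a factor of about $\min(1,\sqrt t/R_j)$, however large the curvature is in the other directions. As in \cite{Pat,Gi,Ge}, the reason is a count of Clifford variables. Here the count is carried out by the Schwarz lemma, applied to a holomorphic family of operators. The resulting products sum to a power of $\log(1/t)$.

One question remains open. When $\dim\sing(V)>0$ and $\phi$ varies along $\sing(V)$, Theorem \ref{A} shows that $\Str(\phi e^{-t\Delta})$ grows at most like a power of $\log(1/t)$, but we do not prove that it converges.

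\section{Background material}

Put $m:=2v$. By Hironaka's theorem, applied to the Nash blow-up of $V$, there is a resolution $\pi:M\to V$, with $M\subset\CP^{n'}$, which is an isomorphism over $\reg(V)$ and on which $T^{1,0}\reg(V)$ extends to a holomorphic subbundle $\hat T$ of $\pi^*T^{1,0}\CP^n$. In particular $\Td(g)$ extends to a smooth closed form on $M$. We pull back $g,E,h,\delta$ to $M$ without changing the notation. Let $g'$ be the Fubini--Study metric of $M$, and set
$$g_\e:=g+\e^2g',\qquad 0<\e\leq1 .$$
The letters $C,c,K$ denote positive constants which may change from line to line. \emph{They never depend on $\e$}, on $t$, or on the points and radii under consideration.

\paragraph{The operators.} Let $\Delta_\e$ be the Hodge--Kodaira Laplacian of $g_\e$ on $F:=\Lambda^{0,\bullet}M\otimes E$. Let $\nabla$ be the natural connection on $F$ and $\nabla'$ its $(1,0)$ part. The Bochner--Kodaira--Nakano identity \cite[Ch.~VII]{De} reads
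\begin{equation}\label{BKN}
\Delta_\e=(\nabla')^t\circ\nabla'+L,\qquad L=L_0+\sum_{a,b}L_{ab}\,\varepsilon_a\iota_b .
\end{equation}
Here $\varepsilon_a,\iota_a$ are the exterior and interior products of a unitary frame, and $L_0,L_{ab}\in\End(E)$ are linear in the curvature $\Theta$ of $E$. Since $\Theta$ is bounded for $g$ and $g_\e\geq g$, we have $|L_0|,|L_{ab}|\leq C$. We will also use the following fact \cite[Ch.~VIII, \S6]{De}:
\begin{itemize}
\item[(M)] For a form $w$ of type $(v,q)$, the density $|w|^2\dvol$ does not increase when the metric increases. For $q=0$ it does not depend on the metric.
\end{itemize}

Let $\sigma_\e(t,x)\in\End(E_x)$ be the supertrace over $\Lambda^{0,\bullet}$ of the kernel of $e^{-t\Delta_\e}$ at $(x,x)$. Define $\Omega_\e(x)\in\End(E_x)$ by $\Omega_\e\dvol_{g_\e}=[\Td(g_\e)\wedge\exp(\frac{\sqrt{-1}}{2\pi}\Theta)]_m$. The local index theorem on the compact manifold $M$ says that $\sigma_\e(t,\cdot)\to\Omega_\e$ as $t\to0$, for each fixed $\e$ \cite[Ch.~4]{BGV}.

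The small time expansions of a heat kernel and of its derivatives on the diagonal are local, and so are the bounds for their remainders, by finite propagation speed \cite{CGT}. Suppose, in particular, that near $x$ there are a holomorphic chart onto the unit ball and a holomorphic frame of $E$ in which $\rho^{-2}g_\e$, $h$ and their inverses satisfy fixed $C^\infty$ bounds. Then
\begin{equation}\label{local}
|\sigma_\e(t,x)-\Omega_\e(x)|\leq Ct\rho^{-m-2}\qquad\text{for all }t>0 .
\end{equation}
For $t\leq\rho^2$ this is the rescaled expansion. For $t\geq\rho^2$ both terms on the left are $O(\rho^{-m})$, because the heat kernel on the diagonal decreases with $t$.

\paragraph{Semialgebraic families.} Sending a line to its orthogonal projector embeds a projective space, isometrically up to a constant factor, in a space of Hermitian matrices. Apply this to $\CP^n$ and $\CP^{n'}$, and multiply the second embedding by $\e$. This identifies $(M,g_\e)$ with a submanifold $M_\e\subset\R^N$, and the $M_\e$ form a bounded semialgebraic family. Unless stated otherwise, distances and Lipschitz constants on $M_\e$ are the Euclidean ones.

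The second fundamental form of $M_\e$ satisfies
\begin{equation}\label{II}
|I\!I(X,JY)|=|I\!I(JX,Y)| .
\end{equation}
Indeed, it is the orthogonal sum of two terms. The first belongs to the complex submanifold $M$ of the product of the projective spaces, and satisfies $I\!I_1(X,JY)=I\!I_1(JX,Y)$. The second belongs to that product in $\R^N$. It is $J$-invariant, so that $I\!I_2(X,JY)=-I\!I_2(JX,Y)$.

\begin{prop}[{\cite[Ch.~4 and 5]{YC}}]\label{tame}
For every semialgebraic family of sets $A\subset\R^N$ of dimension at most $j$ there is $C$ such that, for every ball or cube $\Sigma$ of diameter $\rho$:
\begin{enumerate}
\item $A\cap\Sigma$ is covered by $C(\rho/\rho')^j$ balls of any given radius $\rho'\leq\rho$, and its $j$-dimensional measure is at most $C\rho^j$;
\item $A\cap\Sigma$ has at most $C$ connected components, and any two points of one component are joined in it by a path of length at most $C\rho$.
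\end{enumerate}
\end{prop}

\section{Lipschitz stratifications and almost parallel frames}

\subsection{Lipschitz vector fields}

We use the existence of uniformly Lipschitz stratifications in families, proved by Halupczok and Yin \cite[Theorem 1.3.5, with condition (3) of Definition 1.3.3]{HY}. It provides semialgebraic families of closed sets
$$X^0\subset X^1\subset\dots\subset X^m=M_\e$$
such that $X^j\setminus X^{j-1}$ is empty or a $C^1$ manifold of dimension $j$, and such that the inequalities \eqref{most} below hold. With the conventions of \cite{HY}, the lowest nonempty $X^j$ has constant tangent space, so $X^0\neq\emptyset$ by compactness.

Let $P_a$ be the orthogonal projection onto the tangent space at $a$ of the stratum through $a$. Given $a_0=a\in X^k\setminus X^{k-1}$, $k\geq1$, define a chain as follows. If $a_l\in X^j\setminus X^{j-1}$ with $j\geq1$, let $a_{l+1}$ be a point of $X^{j-1}$ nearest to $a$, and let $d_l:=|a-a_{l+1}|$. The chain ends at a point $a_s\in X^0$. For $0\leq l<s$, and for $b\in X^k$ with $|a-b|<d_0$, Mostowski's inequalities are
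\begin{equation}\label{most}
\|(1-P_a)P_{a_1}\cdots P_{a_l}\|\leq C\frac{d_0}{d_l},\qquad
\|(P_a-P_b)P_{a_1}\cdots P_{a_l}\|\leq C\frac{|a-b|}{d_l}.
\end{equation}
The next statement is due to Mostowski and Parusi\'nski \cite{Mo,Par}. We recall the proof to show that the constant is uniform.

\begin{prop}\label{ext}
Let $\tilde Y:\R^N\to\R^N$ be $\Lambda$-Lipschitz and tangent to the strata at the points of $X^{k-1}$. Then $Y(a):=P_a\tilde Y(a)$ is $C\Lambda$-Lipschitz on $X^k$.
\end{prop}

\begin{proof}
Let $a\in X^k\setminus X^{k-1}$ and $y_l:=\tilde Y(a_l)-\tilde Y(a_{l+1})$, so that $|y_l|\leq2\Lambda d_l$. We have $\tilde Y(a_l)=P_{a_l}\tilde Y(a_l)$ for $l\geq1$, and $\tilde Y(a_s)=0$. Hence $\tilde Y(a)=\sum_{l<s}P_{a_1}\cdots P_{a_l}y_l$, and \eqref{most} gives
$$|Y(a)-\tilde Y(a)|\leq C\Lambda\dist(a,X^{k-1}),\qquad |(P_a-P_b)\tilde Y(a)|\leq C\Lambda|a-b|\quad\text{if }|a-b|<d_0 .$$
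The second inequality settles the case $|a-b|<d_0$. In the other case apply the first one at both $a$ and $b$.
\end{proof}

For $x\in M_\e$ and $1\leq j\leq m$ define
$$R_j(x):=\min\{1,\dist(x,X^{j-1})\},\qquad\text{so that}\quad R_1\geq\dots\geq R_m .$$

\begin{prop}\label{fields}
If $R_j(x)>0$, there is a $j$-dimensional subspace $W_j\subset T_xM_\e$ with the following property. Every unit vector of $W_j$ is the value at $x$ of a tangent vector field $Y:M_\e\to\R^N$ with Lipschitz constant at most $C/R_j(x)$.
\end{prop}

\begin{proof}
Write $R_i=R_i(x)$ and $R_{m+1}=0$, and let $c<1/2$ be small. Let $k\geq j$ be the first index with $R_{k+1}\leq cR_k$. Then $R_k\geq c^mR_j$. A point $y\in X^k$ nearest to $x$ satisfies $|x-y|\leq cR_k$ and $\dist(y,X^{k-1})\geq R_k/2$.

Let $f_1,\dots,f_k$ be an orthonormal basis of the tangent space of the stratum at $y$. The field $\max\{0,1-2|\cdot-y|/R_k\}f_i$ vanishes on $X^{k-1}$, so Prop.~\ref{ext} applies to it. Extend the result to $\R^N$ by Kirszbraun's theorem, apply Prop.~\ref{ext} on $X^{k+1}$, and continue up to $X^m$. We obtain tangent fields $Y_i$ with $Y_i(y)=f_i$ and Lipschitz constant $C_0/R_k$, where $C_0$ does not depend on $c$. Thus $|Y_i(x)-f_i|\leq C_0c$. For small $c$, any $j$-dimensional subspace of the span of the $Y_i(x)$ has the required property.
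\end{proof}

\begin{prop}\label{cover}
Let $1\geq\rho_0\geq\rho_1\geq\dots\geq\rho_m\geq\rho>0$. Consider the points $x\in M_\e$, in a given ball of radius $\rho_0$, such that $\min\{R_j(x),\rho_0\}\leq\rho_j$ for all $j$. They are covered by $C\rho_1\cdots\rho_m/\rho^m$ balls of radius $\rho$, and they form a set of volume at most $C\rho_1\cdots\rho_m$.
\end{prop}

\begin{proof}
If $\rho_j<\rho_{j-1}$, these points lie within $\rho_j$ of $X^{j-1}$. By Prop.~\ref{tame}, each ball of radius $\rho_{j-1}$ in a cover can therefore be replaced by $C(\rho_{j-1}/\rho_j)^{j-1}$ balls of radius $\rho_j$. After $m$ steps we have $C\rho_1\cdots\rho_m/\rho_m^m$ balls of radius $\rho_m$. Now apply Prop.~\ref{tame} to $M_\e$ in each of them.
\end{proof}

\subsection{Unitary frames}

The essential point in the next proposition is the product $\theta_i\theta_j$ in the second estimate.

\begin{prop}\label{frames}
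There is $c_0\in(0,1)$ with the following property. Let $B$ be the geodesic ball in $(M,g_\e)$ with center $x$ and radius $\ell$. Put $\theta_j:=\ell/R_{2j-1}(x)$, and let $\mu\leq v$ be such that $\theta_\mu\leq c_0$. Then there are orthonormal, locally Lipschitz vector fields $e_1,\dots,e_\mu$ of type $(1,0)$ on $B$ such that
$$|\nabla e_j|\leq C\theta_j/\ell,\qquad|\langle\nabla e_i,e_j\rangle|\leq C\theta_i\theta_j/\ell .$$
\end{prop}

\begin{proof}
For a scalar or vector valued function $f$, write $f=O(a)$ if $|f|+\ell|df|\leq Ca$ on $B$. Choose successively unit vectors $f_j\in W_{2j-1}$ orthogonal to $f_i$ and $Jf_i$ for all $i<j$. Let $Y_j$ be their extensions from Prop.~\ref{fields}. Since $d(JY_j)=J\nabla Y_j+I\!I(\cdot,JY_j)$, \eqref{II} gives $|d(JY_j)|\leq C|dY_j|$. Hence the $\mathbb C^N$-valued functions $Z_j:=(Y_j-\sqrt{-1}JY_j)/\sqrt2$ satisfy $Z_j=z_j+O(\theta_j)$, where the constant vectors $z_j:=Z_j(x)$ are orthonormal.

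Let $G_{ik}:=\langle Z_i,z_k\rangle=\delta_{ik}+O(\theta_i)$. For small $c_0$ this matrix is invertible, and $G^{-1}=1-(G-1)G^{-1}$ shows that $(G^{-1})_{ik}=\delta_{ik}+O(\theta_i)$. Therefore
$$Z_i':=\sum_k(G^{-1})_{ik}Z_k=z_i+a_i,\qquad a_i=O(\theta_i),\qquad a_i\perp z_1,\dots,z_\mu .$$
The Gram matrix of the $Z_i'$ is $H_{ik}=\delta_{ik}+\langle a_i,a_k\rangle=\delta_{ik}+O(\theta_i\theta_k)$. By the binomial series, $p:=H^{-1/2}$ has the same form. The fields $e_i:=\sum_kp_{ik}Z_k'$ are orthonormal, and $e_i=\sum_kp_{ik}z_k+a_i'$, with $a_i'=O(\theta_i)$ orthogonal to every $z_k$. Since $\nabla$ is the tangential part of $d$, the first estimate follows. The second follows from
$$\langle de_i,e_j\rangle=\sum_k\overline{p_{jk}}\,dp_{ik}+\langle da_i',a_j'\rangle.\qedhere$$
\end{proof}

\section{Some uniform results}

Throughout this section norms refer to $g_\e$.

\subsection{Counting eigenvalues}

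The full covariant derivative is not uniformly controlled by $\nabla'$, but the derivative along a Lipschitz field is.

\begin{prop}\label{direc}
Let $Y$ be a real Lipschitz vector field with $|Y|\leq C$ and $|\nabla Y|\leq C/\rho$, where $\rho\leq1$. Then for all $u\in W^{1,2}(M,F)$
$$\|\nabla_Yu\|\leq C(\|\nabla'u\|+\rho^{-1}\|u\|).$$
\end{prop}

\begin{proof}
Only the $(0,1)$ part $Y''$ of $Y$ needs an argument. By Cartan's formula, $\nabla_{Y''}u$ differs from $\iota_{Y''}\db u+\db(\iota_{Y''}u)$ by a term bounded by $C|\nabla Y||u|$. By \eqref{BKN}, $\|\db w\|\leq\|\nabla'w\|+C\|w\|$ for every $w$. Apply this to $w=u$ and to $w=\iota_{Y''}u$.
\end{proof}

The next proposition reduces all degrees to forms of type $(v,0)$, for which the comparison with a fixed metric on $M$ is that of \cite{B2}.

\begin{prop}\label{small}
There is $a\in(0,1)$ such that, for all measurable $A\subset M$ and $u\in W^{1,2}(M,F)$,
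$$\int_A|u|^2\dvol_{g_\e}\leq C\vol_g(A)^a\,(\|\nabla'u\|^2+\|u\|^2).$$
\end{prop}

\begin{proof}
We may assume that $u$ has type $(0,q)$. Conjugation and $h$ turn $u$ into an $E^*$-valued $(q,0)$-form $w$ with $|w|=|u|$ and $|\db w|=|\nabla'u|$.

Up to a constant, the Fubini--Study metric is the sum of the squares of the $\mathcal O(2)$-valued holomorphic forms $z_idz_j-z_jdz_i$. Take these forms on $\CP^n$, and $\e$ times these forms on $\CP^{n'}$. We get holomorphic $1$-forms $\xi_b$ on $M$, with values in Hermitian line bundles independent of $\e$, such that $\sum_b|\xi_b(X)|^2=|X|^2$ on $T^{1,0}M$. It follows that the $(v,0)$-forms $w_I:=w\wedge\xi_I$, $|I|=v-q$, satisfy
$$\sum_I|w_I|^2=|w|^2,\qquad|\db w_I|\leq|\db w| .$$

By (M), replacing $g_\e$ with $g_1$ preserves $|w_I|^2\dvol$ and does not increase $\|\db w_I\|$. The elliptic estimate and the Sobolev inequality on the fixed manifold $(M,g_1)$ bound $w_I$ in $L^p(M,g_1)$, for some $p>2$, by $C(\|\nabla'u\|+\|u\|)$. H\"older's inequality then gives the assertion with $\vol_{g_1}(A)^{1-2/p}$ in place of $\vol_g(A)^a$.

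Finally, the function $\dvol_g/\dvol_{g_1}$ is real analytic and not identically zero, so one of its negative powers is integrable. By H\"older's inequality again, $\vol_{g_1}(A)\leq C\vol_g(A)^c$.
\end{proof}

For an open set $U\subset M$, let $\Delta_U\geq0$ be the Dirichlet realization of $\Delta_\e$ on $U$.

\begin{prop}\label{count}
Suppose that $U\subset M_\e$ lies in a Euclidean ball of radius $\ell$. Then for $0<t\leq\min\{1,\ell^2\}$
$$\Tr(1+t\Delta_U)^{-m}\leq C(\ell^2/t)^v\log^K(2/t).$$
\end{prop}

\begin{proof}
Let $0<r\leq\min\{1,\ell\}$, and let $\mathcal E\subset W_0^{1,2}(U,F)$ be a subspace on which $r\|\nabla'u\|\leq\|u\|$. By \eqref{BKN}, the min-max principle and a dyadic summation, it is enough to prove
\begin{equation}\label{dim}
\dim\mathcal E\leq C(\ell/r)^m\log^K(2/r).
\end{equation}

\emph{Step 1: removing a thin set.} Let $A:=\{R_m\leq\eta\}$, with $\eta<1$. Then $\pi(A)$ lies within $\eta$ of $\pi(X^{m-1})$, so $\vol_g(A)\leq C\eta$ by Prop.~\ref{tame}. Take $\eta=cr^{2/a}$. By Prop.~\ref{small}, $\int_A|u|^2\leq\frac14\|u\|^2$ for $u\in\mathcal E$.

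\emph{Step 2: choosing vector fields.} For each $\rho\leq1$ there is a set $\mathcal Y_\rho$ of at most $C$ tangent fields, bounded by $C$ and $(C/\rho)$-Lipschitz, with the following property. Wherever $R_j\geq\rho$, the values of some $j$ of them are within $1/(4m)$ of an orthonormal system.

To construct it, take a grid of cubes of side $c\rho$, and fix $j$. In each cube that meets $\{R_j\geq\rho\}$ choose a point of this set, and extend an orthonormal basis of $W_j$ by Prop.~\ref{fields}. Multiply by a cut-off function equal to $1$ on the cube and supported in its double. Divide the cubes into $3^N$ classes with separated doubles, and add the fields with the same index within each class.

For $x\in U\setminus A$, let $\rho_j$ be the largest number $2^{-i}r$, $i\geq0$, which does not exceed $R_j(x)$. Choose successively $Y_j\in\mathcal Y_{\rho_j}$ so that $Y_j(x)$ has distance at least $c$ from the span of $Y_1(x),\dots,Y_{j-1}(x)$. There are $T\leq C\log^m(2/r)$ possible choices of $(\rho_j,Y_j)_{j\leq m}$. They divide $U\setminus A$ into measurable sets $G_1,\dots,G_T$. Cover $U$ by $C(\ell/r)^m$ balls of radius $r$ and use Prop.~\ref{cover} with $\rho_0=r$. This gives
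\begin{equation}\label{volG}
\vol_{g_\e}(G_\nu)\leq C(\ell/r)^m\rho_1\cdots\rho_m .
\end{equation}

\emph{Step 3: averaging along the flows.} Fix $\nu$, let $\varphi^j_s$ be the flow of $Y_j$, and let $\kappa>0$ be small. Define $(S_ju)(x)$ as the mean, over $0\leq s\leq\kappa\rho_j$, of $u(\varphi^j_sx)$ transported back to $x$ along the flow line. For these $s$, Gronwall's inequality shows that $\varphi^j_s-\mathrm{id}$ is $C\kappa$-Lipschitz. Hence $\|S_j\|\leq C$, and by Prop.~\ref{direc}
$$\|u-S_ju\|\leq C\kappa\rho_j\|\nabla_{Y_j}u\|\leq C\kappa\|u\|,\qquad u\in\mathcal E .$$
Put $S^\nu:=S_m\cdots S_1$. Since $1-S^\nu=\sum_jS_m\cdots S_{j+1}(1-S_j)$, we have $\|u-S^\nu u\|\leq C\kappa\|u\|$ on $\mathcal E$.

Up to parallel transport, $(S^\nu u)(x)$ is the mean of $u\circ\Phi$ over the box $\prod_j[0,\kappa\rho_j]$, where $\Phi(s):=\varphi^1_{s_1}\circ\dots\circ\varphi^m_{s_m}(x)$. The shorter flows act first, so the flow of $Y_j$ takes place within $C\kappa\rho_j$ of $x$. Varying one coordinate at a time we find
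$$\Big|\Phi(s)-\Phi(s')-\sum_j(s_j-s_j')Y_j(x)\Big|\leq C\kappa|s-s'| .$$
For $x\in G_\nu$ and small $\kappa$, the map $\Phi$ is therefore uniformly bi-Lipschitz. So the kernel of $S^\nu$ at $x$ has squared $L^2$ norm at most $C/(\kappa^m\rho_1\cdots\rho_m)$. By \eqref{volG}, the Hilbert--Schmidt norm satisfies
$$\|1_{G_\nu}S^\nu\|^2_{HS}\leq C\kappa^{-m}(\ell/r)^m .$$

\emph{Step 4: conclusion.} Take $\kappa=cT^{-1/2}$. For $u\in\mathcal E$, Steps 1 and 3 give
$$\|u\|^2\leq\tfrac12\|u\|^2+2\sum_\nu\|1_{G_\nu}S^\nu u\|^2 .$$
Summing over an orthonormal system in $\mathcal E$, we get $\dim\mathcal E\leq CT^{1+v}(\ell/r)^m$. This is \eqref{dim}.
\end{proof}

Taking $U=M$ we obtain in particular
\begin{equation}\label{trace}
\Tr e^{-t\Delta_\e}\leq Ct^{-v}\log^K(2/t),\qquad0<t\leq1 .
\end{equation}

\begin{prop}\label{speed}
Let $0<t\leq1$ and $\ell=\sqrt t\log(2/t)$. Let $A\subset U$ have geodesic distance at least $\ell/2$ from $M\setminus U$. Then for every $k$ the trace norm of $(e^{-t\Delta_\e}-e^{-t\Delta_U})1_A$ is at most $C_kt^k$.
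\end{prop}

\begin{proof}
We follow \cite{CGT}. Write $e^{-t\lambda^2}=(4\pi t)^{-1/2}\int e^{-s^2/4t}\cos(s\lambda)\,ds$. Split the integral with a cut-off function of $s/\ell$ which equals $1$ for $|s|\leq\ell/4$ and is supported in $|s|<\ell/2$. By finite propagation speed, the first part acts in the same way for the two operators on sections supported in $A$. Integration by parts bounds the second part by $C_kt^k(1+t\lambda^2)^{-m}$ for every $k$. Now apply Prop.~\ref{count} with a fixed ball containing $M_\e$.
\end{proof}

\subsection{Cancellation in the supertrace}

\begin{prop}\label{cancel}
Let $B$ be the geodesic ball with center $x$ and radius $\ell\leq1$. Let $0<t\leq\ell^2$, and let $\phi\in L^\infty(B,\End(E))$ satisfy $|\phi|\leq1$. Then
$$|\Str(\phi e^{-t\Delta_B})|\leq C(\ell^2/t)^v\log^K(2/t)\prod_{j=1}^m\min\Big\{1,\frac{\ell}{R_j(x)}\Big\}.$$
\end{prop}

\begin{proof}
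Take the largest $\mu$ allowed in Prop.~\ref{frames}. If there is none, the product is bounded from below and Prop.~\ref{count} suffices. Since $R_{2j}\leq R_{2j-1}$, and $\theta_j>c_0$ for $j>\mu$, it is enough to prove the estimate with $\theta_1^2\cdots\theta_\mu^2$ in place of the product.

\emph{Step 1: splitting the connection.} Let $\nabla^0$ be the connection on $T^{1,0}B$ which makes $e_1,\dots,e_\mu$ parallel and is the projection of $\nabla$ on their orthogonal complement. Identify $\Lambda^{0,\bullet}B$ with $\Lambda^\bullet T^{1,0}B$, and complete the $e_j$ pointwise to a unitary frame. On $F$ we have
$$\nabla=\nabla^0+A,\qquad A=\sum_{a,b}A_{ab}\,\varepsilon_a\iota_b .$$
Here $A_{ab}=0$ if $a,b>\mu$. By Prop.~\ref{frames}, $|A_{ab}|\leq C\theta_a\theta_b/\ell$ if $a,b\leq\mu$, and $|A_{ab}|=|A_{ba}|\leq C\theta_a/\ell$ if $a\leq\mu<b$.

For $j\leq\mu$ put
$$\gamma_{2j-1}:=\varepsilon_j+\iota_j,\qquad\gamma_{2j}:=\sqrt{-1}(\varepsilon_j-\iota_j),\qquad\vartheta_{2j-1}=\vartheta_{2j}:=\theta_j .$$
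The $\gamma_k$ are anticommuting odd unitary involutions. They commute with $\nabla^0$ and $\phi$, and they preserve $W^{1,2}_0(B,F)$. The conjugations by the $\gamma_k$ are commuting involutions of $\End(F)$. Decompose $A=\sum_IA_I$ and $L=\sum_IL_I$, where $I\subset\{1,\dots,2\mu\}$ and the component of index $I$ anticommutes with $\gamma_k$ for $k\in I$ and commutes with it for $k\notin I$. Expressing $\varepsilon_j,\iota_j$ through $\gamma_{2j-1},\gamma_{2j}$, we see that only $|I|\leq2$ occurs, and that
\begin{equation}\label{AI}
|A_I|\leq C\ell^{-1}\prod_{k\in I}\vartheta_k,\qquad|L_I|\leq C\ell^{-2}\prod_{k\in I}\vartheta_k .
\end{equation}
For the second inequality we used $|L_I|\leq C$ and $\vartheta_k\geq\ell$.

\emph{Step 2: a holomorphic family.} For $z\in\mathbb C^{2\mu}$ put $z^I:=\prod_{k\in I}z_k$, and let $\nabla'_z$ be the $(1,0)$ part of $\nabla^0+\sum_Iz^IA_I$. On $W_0^{1,2}(B,F)$ consider the forms
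$$Q_z(u,w):=\langle\nabla'_zu,\nabla'_{\bar z}w\rangle+\sum_Iz^I\langle L_Iu,w\rangle .$$
They are closed, sectorial and polynomial in $z$. So they define operators $H_z$ such that $e^{-tH_z}$ is holomorphic in $z$ \cite[Ch.~VII, \S4 and Ch.~IX, \S2]{Ka}. By \eqref{BKN}, $H_{(1,\dots,1)}=\Delta_B$.

On the polydisc $\mathbb D:=\{|z_k|\leq1/\vartheta_k\}$, which contains $(1,\dots,1)$ in its interior, \eqref{AI} gives
$$\big|Q_z(u,u)-\|\nabla'u\|^2\big|\leq\tfrac12\|\nabla'u\|^2+C\ell^{-2}\|u\|^2 .$$
Recall that $t\leq\ell^2$. For a large constant $C_1$, the operator $T_z:=tH_z+C_1$ therefore has numerical range in the sector $|\arg|\leq\pi/6$, and the real part of its form is at least $c(1+t\Delta_B)$. The first property gives $\|T_z^me^{-T_z}\|\leq C$. The second gives
$$T_z^{-1}=(1+t\Delta_B)^{-1/2}\,G_z\,(1+t\Delta_B)^{-1/2},\qquad\|G_z\|\leq C .$$
Write $e^{-tH_z}=e^{C_1}T_z^{-m}\,T_z^me^{-T_z}$. By H\"older's inequality for Schatten norms, its trace norm is at most $C\Tr(1+t\Delta_B)^{-m}$. By Prop.~\ref{count}, the function $f(z):=\Str(\phi e^{-tH_z})$ satisfies
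$$\sup_{\mathbb D}|f|\leq C(\ell^2/t)^v\log^K(2/t).$$
It is holomorphic inside $\mathbb D$, as a bounded pointwise limit of traces over finite dimensional subspaces.

\emph{Step 3: parity.} Conjugation by $\gamma_k$ changes the sign of $z_k$ in $H_z$. It fixes $\phi$ and reverses the grading. Hence $f$ is odd in each variable, and $f(z)/(z_1\cdots z_{2\mu})$ is holomorphic. By the maximum principle
$$|f(1,\dots,1)|\leq\vartheta_1\cdots\vartheta_{2\mu}\sup_{\mathbb D}|f|=\theta_1^2\cdots\theta_\mu^2\sup_{\mathbb D}|f|.\qedhere$$
\end{proof}

\begin{teo}\label{unif}
For $0<t\leq1$ and $0<\e\leq1$,
\begin{equation}\label{U1}
\int_M|\sigma_\e(t,x)|\dvol_{g_\e}\leq C\log^K(2/t),\qquad\int_M|\Omega_\e|\dvol_{g_\e}\leq C .
\end{equation}
Moreover, for every $\alpha>0$ there are $C,\beta>0$ such that
\begin{equation}\label{U2}
\int_M\delta^\alpha\,|\sigma_\e(t,x)-\Omega_\e(x)|\dvol_{g_\e}\leq Ct^\beta .
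\end{equation}
\end{teo}

\begin{proof}
For the first inequality we may assume, by \eqref{trace}, that $t$ is small. Put $\ell=\sqrt t\log(2/t)$. Cut $M_\e$ by a grid of cubes of side $c\ell$, and take connected components. By Prop.~\ref{tame} each cube contains at most $C$ pieces, each of geodesic diameter less than $\ell/2$. Choose a point $x_A$ in each piece $A$. Apply Props.~\ref{speed} and \ref{cancel} to the geodesic ball of radius $\ell$ about $x_A$, and take the supremum over all $\phi$ supported in $A$. This gives
$$\int_A|\sigma_\e|\dvol_{g_\e}\leq C\log^K(2/t)\prod_j\min\{1,\ell/R_j(x_A)\}+Ct^m .$$
There are at most $C\ell^{-m}$ pieces, so the last terms have a bounded sum.

Let $\rho_j$ be the smallest power of $2$ which is at least $\max\{\ell,R_j(x_A)\}$. The product above is at most $C\ell^m/(\rho_1\cdots\rho_m)$. By Prop.~\ref{cover} with $\rho_0=1$, at most $C\rho_1\cdots\rho_m/\ell^m$ pieces have a given sequence $(\rho_j)$. There are at most $C\log^m(2/t)$ such sequences. This proves the first inequality.

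The connection on $T^{1,0}M_\e\subset\mathbb C^N$ is the projection of the trivial one. Hence $\Td(g_\e)$ is the pull-back, by the Gauss map, of a fixed smooth form on the Grassmannian of $v$-planes in $\mathbb C^N$. Also, $\Theta$ locally comes from a smooth form on $\CP^n$. So $\int|\Omega_\e|\dvol_{g_\e}$ is at most a constant times the volume of the graph of the Gauss map. These graphs form a bounded semialgebraic family, and Prop.~\ref{tame} gives the second inequality.

For \eqref{U2}, fix a finite holomorphic atlas of $M$, with frames of $E$. In it $g_\e$ and $h$ are bounded with all their derivatives, uniformly in $\e$. By the \L ojasiewicz inequality, the eigenvalues of $g_\e(x)\geq g(x)$ are at least $\lambda:=c\,\delta(x)^K$. Normalize $g_\e(x)$ by a linear change of coordinates and dilate by $\rho=c\lambda^{3/2}$. The hypothesis of \eqref{local} is then satisfied, so $|\sigma_\e-\Omega_\e|\leq Ct\delta^{-K}$. Use this where $\delta\geq\eta$, and \eqref{U1} where $\delta<\eta$. The left side of \eqref{U2} is at most
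$$Ct\eta^{-K}+C\eta^\alpha\log^K(2/t),$$
and we take $\eta=t^{1/(2K)}$.
\end{proof}

Call a section $\phi$ of $\End(E)$ \emph{admissible} if $\phi=\phi_0+\phi_1$, where $\phi_0$ is smooth on $V$ and holomorphic near $\sing(V)$, and $\phi_1$ is measurable with $|\phi_1|\leq C\delta^\alpha$ for some $\alpha>0$.

\begin{prop}\label{adm}
If $\phi$ is admissible, there are $C,\beta>0$ such that for all $t,\e\in(0,1]$
$$\Big|\Str(\phi e^{-t\Delta_\e})-\int_M\tr(\phi\,\Omega_\e)\dvol_{g_\e}\Big|\leq Ct^\beta .$$
\end{prop}

\begin{proof}
For $\phi_1$ this is \eqref{U2}. For $\phi_0$, the vanishing of $\Str$ on supercommutators gives
$$\frac d{dt}\Str(\phi_0e^{-t\Delta_\e})=\Str\big([\db,\phi_0]\,\db^te^{-t\Delta_\e}\big).$$
The right side is an integral over a fixed compact subset of $\reg(V)$. It therefore equals a finite sum $\sum_{j\geq1}b_j(\e)t^{-j}$ plus a remainder bounded uniformly in $t$ and $\e$. For each $\e>0$, $\Str(\phi_0e^{-t\Delta_\e})$ has the finite limit $\int\tr(\phi_0\Omega_\e)\dvol_{g_\e}$ as $t\to0$. So all the $b_j(\e)$ vanish, and it remains to integrate from $0$ to $t$.
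\end{proof}

\section{Applications to complex projective varieties}

\subsection{The local index theorem}

We first let $\e\to0$. For forms of type $(v,0)$ such a convergence result is proved in \cite{B3}, and related results in other degrees are in \cite{B4}.

\begin{prop}\label{limit}
For each $t>0$, the kernel of $e^{-t\Delta_\e}$ converges to that of $e^{-t\Delta}$ as $\e\to0$, locally uniformly on $\reg(V)\times\reg(V)$. The operator $e^{-t\Delta}$ is trace class. For every $q$ and every bounded measurable section $\phi$ of $\End(E)$,
$$\Tr(\phi e^{-t\Delta_{\e,q}})\longrightarrow\Tr(\phi e^{-t\Delta_q}).$$
\end{prop}

\begin{proof}
The antilinear Hodge star carries our operators to $E^*$-valued $(v,\bullet)$-forms. There $\Delta_\e$ becomes $D_\e^2$, with $D_\e=\db+\db^t$, and $\Delta$ becomes $D_0^2$, with $D_0=\db_{\max}+(\db_{\max})^*$.

Let $f$ be smooth with compact support in $\reg(V)$, and let $u_\e:=(D_\e-\sqrt{-1})^{-1}f$. The $g_\e$-norms of $u_\e$, $\db u_\e$ and $\db^tu_\e$ are bounded. By interior elliptic estimates, every sequence $\e\to0$ has a subsequence along which $u_\e$ converges in $C^\infty_{\rm loc}(\reg(V))$ to some $u$. By Fatou's lemma, $u$, $\db u$ and $\db^tu$ are square integrable for $g$.

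Let $w\in\mathcal D(\db_{\max})$. By (M), $w$ and $\db w$ are square integrable for $g_\e$. A $\db$-equation between $L^2$ forms extends across a proper analytic subset \cite[Ch.~VIII, \S7]{De}, so
$$\langle u_\e,\db w\rangle_{g_\e}=\langle\db^tu_\e,w\rangle_{g_\e}.$$
By (M) again, the $g_\e$-norms of $w$ and $\db w$ on $\{\delta<\eta\}$ tend to $0$ with $\eta$, uniformly in $\e$. Hence the identity passes to the limit, and $u\in\mathcal D((\db_{\max})^*)$. We conclude that $u=(D_0-\sqrt{-1})^{-1}f$. The norms also converge, because $\|u_\e\|^2_{g_\e}=\operatorname{Im}\langle u_\e,f\rangle_{g_\e}$.

Identify the $L^2$ spaces by the positive fiberwise isometries, which tend to the identity in $C^\infty_{\rm loc}(\reg(V))$. We have shown that $D_\e\to D_0$ in the strong resolvent sense. So the heat operators converge strongly. Their kernels are bounded in $C^\infty_{\rm loc}$, and hence converge locally uniformly.

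By \eqref{trace} and Fatou's lemma, $e^{-t\Delta}$ is trace class. Finally, Prop.~\ref{small}, applied to the eigenforms of $\Delta_\e$, gives together with \eqref{trace}
$$\Tr(1_Ae^{-t\Delta_\e})\leq C\vol_g(A)^a\,\Tr\big((1+\Delta_\e)e^{-t\Delta_\e}\big)\leq C_t\vol_g(A)^a .$$
With $A=\{\delta<\eta\}$, this shows that the traces converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Combine Theorem \ref{unif}, Prop.~\ref{limit} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Write $\phi=\phi_0+\phi_1$, where $\phi_0$ is smooth and equal to $\phi(Z)$ near each $Z$. Then $|\phi_1|\leq C\delta^\alpha$, so $\phi$ is admissible. By Props.~\ref{adm} and \ref{limit}, we only have to compute the limit of $\int_M\phi\,\Td(g_\e)\wedge\ch(E,h)$ as $\e\to0$.

For $\phi_1$ the limit is $\int\phi_1\Td(g)\wedge\ch(E,h)$. This follows from the second inequality in \eqref{U1} and the convergence $g_\e\to g$ in $C^\infty_{\rm loc}(\reg(V))$.

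By Stokes' theorem, $c_Z(E)$ does not depend on $\tilde g$. We can therefore use one Hermitian metric $\tilde g$ on $M$ which differs from $g$ only in a compact subset of the neighborhoods where $\phi_0=\phi(Z)$. Write $\Td(g_\e)-\Td(\tilde g)=d\psi_\e$, where $\psi_\e$ is the Chern--Simons form. On the support of $d\phi_0$ we have $\psi_\e\to0$ uniformly. So the limit for $\phi_0$ is
$$\int_M\phi_0\Td(\tilde g)\wedge\ch(E,h)=\int_M\phi_0\Td(g)\wedge\ch(E,h)+\sum_Z\phi(Z)\,c_Z(E).$$

If $Z$ is a point $p$, choose $U$ so that $E|_U$ is trivial. Then $\ch(E,h)-\rk(E)$ is exact on $\pi^{-1}(U)$, while $\Td(\tilde g)-\Td(g)$ is closed with compact support. Hence $c_p(E)=\rk(E)\tau_p$.
\end{proof}

\begin{rem}
The number $\tau_p$ is the difference of the Todd numbers of $T^{1,0}M$ and $\hat T$, localized on $\pi^{-1}(p)$. For a curve whose branches at $p$ have multiplicities $m_i$, it equals $-\frac12\sum_i(m_i-1)$. For the vertex of the cone over a smooth curve of degree $d$ and genus $\gamma$, it equals $\frac13(d+\gamma-1)$.
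\end{rem}

\subsection{Relative analytic torsion}

In this subsection the singularities of $V$ are isolated, and $\e=0$ refers to $(\reg(V),g)$.

\begin{proof}[Proof of Theorem \ref{C}]
Put $\mathcal N^E_\e(t):=\sum_q(-1)^qq\Tr e^{-t\Delta_{\e,q}}$. For $\operatorname{Re}s>v$,
$$\Gamma(s)\,\zeta^E_\e(s)=\int_0^\infty t^{s-1}\big(\mathcal N^E_\e(t)-\mathcal N^E_\e(\infty)\big)\,dt .$$

We begin with large times. The sheaves of $(v,\bullet)$-forms that lie locally in $\mathcal D(\db_{\max})$ are a fine resolution of $\pi_*\mathcal K_M$, where $\mathcal K_M$ is the canonical sheaf, and $R^j\pi_*\mathcal K_M=0$ for $j>0$ \cite{PS,Ru}. Tensoring with $E^*$ and using duality, we get $\dim\ker\Delta_{\e,q}=\dim H^q(M,E)$ for all $\e\in[0,1]$. By Prop.~\ref{limit} the heat traces converge for every $t$, and therefore so do the eigenvalues. It follows that $\mathcal N^E_\e(\infty)$ does not depend on $\e$, and that the positive eigenvalues stay away from $0$. So the integral over $[1,\infty)$ is an entire function of $s$ which converges locally uniformly as $\e\to0$.

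It remains to study
$$I_\e(s):=\int_0^1t^{s-1}\big(\mathcal N_\e^{E_1}(t)-\mathcal N_\e^{E_0}(t)\big)\,dt .$$
By \eqref{trace}, $I_\e\to I_0$ for $\operatorname{Re}s>v$. Since $1/\Gamma$ vanishes at $0$, the theorem follows from this claim: on a half-plane $\operatorname{Re}s>-\beta$, the functions $I_\e$, $\e>0$, have at most simple poles at $0,1,\dots,v$, and they converge locally uniformly away from these points.

Every bundle on $V$ carries a metric for which it has a unitary holomorphic frame near each singular point. So it is enough to prove the claim in two cases.

\emph{Case 1: both bundles have such frames.} They are then holomorphically isometric near $\sing(V)$. By Prop.~\ref{speed}, a smaller neighborhood of $\sing(V)$ contributes $O(t)$ to $\mathcal N^{E_1}_\e-\mathcal N^{E_0}_\e$, uniformly in $\e$. On its complement the local heat expansions are uniform. Thus
$$\mathcal N_\e^{E_1}(t)-\mathcal N_\e^{E_0}(t)=\sum_{j=0}^vb_j(\e)t^{-j}+O(t)$$
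uniformly in $\e$, and the $b_j(\e)$ converge as $\e\to0$. The claim follows from Prop.~\ref{limit} and dominated convergence.

\emph{Case 2: $E_0$ and $E_1$ are one bundle with two metrics.} Join the metrics by a smooth path $h_u$, $0\leq u\leq1$, and put $\phi_u:=h_u^{-1}\partial_uh_u$. On the compact manifold $M$ we have the variation formula \cite{RS,BGS}
$$\partial_u\,\mathcal N_\e^{h_u}(t)=t\,\partial_t\Str(\phi_ue^{-t\Delta_\e^{h_u}}).$$
Each $\phi_u$ is admissible: near a singular point $p$, subtract the constant matrix $\phi_u(p)$ in a holomorphic frame. The constants of the third section depend on $h$ only through finitely many derivatives of $h$ and $h^{-1}$ in fixed frames, so they are uniform in $u$. By Prop.~\ref{adm}, the function
$$\chi_\e(t):=\int_0^1\Str(\phi_ue^{-t\Delta^{h_u}_\e})\,du$$
satisfies $|\chi_\e(t)-\chi_\e(0)|\leq Ct^\beta$. By Prop.~\ref{limit}, $\chi_\e(t)$ converges as $\e\to0$ for each $t>0$. Hence $\chi_\e(0)$ converges too. Finally,
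$$I_\e(s)=\int_0^1t^s\chi_\e'(t)\,dt=\chi_\e(1)-\chi_\e(0)-s\int_0^1t^{s-1}\big(\chi_\e(t)-\chi_\e(0)\big)\,dt .$$
The right side is holomorphic for $\operatorname{Re}s>-\beta$ and converges there locally uniformly. This proves the claim and the theorem.
\end{proof}

\end{document}
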